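\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\allowdisplaybreaks

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem*{remark*}{Remark}
\newtheorem*{thm*}{Theorem}
\numberwithin{equation}{section}

\newcommand{\pr}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\Sg}{\Sigma}
\newcommand{\g}{\gamma}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Vacuum extensions of untrapped regions]{Asymptotically flat vacuum extensions of regions with untrapped boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

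\begin{abstract}
Bartnik's quasi-local mass is an infimum over asymptotically flat extensions of a bounded region, and it is a basic problem to decide whether any extension exists. Known constructions need the boundary to be close to a model or to satisfy a curvature condition. We solve the spacetime version of this problem, with horizons allowed, for all untrapped boundaries. Every compact region in a three-dimensional orientable vacuum initial data set, with one null expansion positive on each boundary component, lies in a complete vacuum initial data set that is exactly Schwarzschild near infinity. It also lies in a closed one. There is no smallness, symmetry, curvature or genus assumption. The proof uses collars of Mantoulidis--Schoen type that are almost null.
\end{abstract}

\maketitle

\section{Introduction and results}

Bartnik~\cite{Bartnik-89,Bartnik-97} measures the mass of a bounded region $\Omega$ of an initial data set by placing it in asymptotically flat initial data sets and minimizing their ADM mass. Here an initial data set is a Riemannian $3$-manifold $(M,\g)$ with a symmetric $2$-tensor $K$. It is called \emph{vacuum} if
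\begin{equation}\label{constraints}
R(\g)+(\tr_\g K)^2-|K|_\g^2=0,\qquad \dv_\g K-d\tr_\g K=0,
\end{equation}
and \emph{time-symmetric} if $K=0$. The competitors in Bartnik's definition satisfy the dominant energy condition and a condition that excludes horizons.

Even before horizons are excluded, it is not clear that there is a competitor. This is the \emph{extension problem} raised by Bartnik; see~\cite[Section 1]{Anderson} for its time-symmetric form and~\cite[Section 3.4]{McCormick} for the spacetime setting. An extension has to match four quantities on $\Sg=\pr\Omega$: the induced metric $g$, the mean curvature $H$ with respect to the outward unit normal $\nu$, and
\begin{equation*}
P=\tr_\Sg K,\qquad \omega=K(\nu,\cdot)|_{T\Sg}.
\end{equation*}
One usually assumes that $\Sg$ is \emph{untrapped}, that is, $H>|P|$. The problem is hardest if the extension has to be vacuum and to join $\Omega$ smoothly. It then asks which bounded pieces of vacuum initial data occur in isolated vacuum systems.

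In the time-symmetric case, Bartnik's parabolic method~\cite{Bartnik-93} gives scalar flat extensions when $H>0$ and $g$ has positive Gaussian curvature~\cite{Shi-Tam}, and under some weaker curvature conditions~\cite{Lin}. Mantoulidis and Schoen~\cite{M-S} treated minimal spheres for which $-\Delta_g+\frac12R(g)$ is a positive operator. They attach a collar along which $g$ is deformed to a round metric without changing the area form, and they glue the round end to a Schwarzschild manifold. Alaee, Cabrera Pacheco and Cederbaum~\cite{ACC} showed that such a collar also carries a solution of a further constraint, namely a divergence-free electric field. For recent work under a spectral condition, see~\cite{Chau-Han}.

Less is known when $K\neq0$. Chru\'sciel and Cong~\cite{CC} proved that vacuum data always extend a short distance beyond a boundary. Global vacuum extensions are known for data close to Euclidean space, by work of Czimek~\cite{Czimek}, Aretakis--Czimek--Rodnianski~\cite{ACR}, Czimek--Rodnianski~\cite{CR} and Mao--Oh--Tao~\cite{MOT}, and for data close to Schwarzschild spheres, by work of Ellithy~\cite{Ellithy}. McCormick and Wolff~\cite{MW} adapted collars to the spacetime setting. They allow matter and treat special data, for example with $\omega=0$, constant $H$ and $P$, and positive Gaussian curvature. In return they obtain mass estimates and can exclude trapped surfaces. We know of no earlier result that covers arbitrary untrapped spheres, even with matter allowed.

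Our main result is Theorem~\ref{thm-main}, which has the following consequence.

\begin{thm*}
Let $\Omega$ be a compact connected domain with smooth non-empty boundary in an orientable vacuum initial data set. Suppose that on each component of $\pr\Omega$,
\begin{equation}\label{hyp}
H+P>0\ \text{ everywhere}\qquad\text{or}\qquad H-P>0\ \text{ everywhere}.
\end{equation}
Then, for every $m>0$, the region $\Omega$ is contained in a smooth, complete vacuum initial data set that coincides with the end of the spatial Schwarzschild manifold of mass $m$ outside a compact set. It is also contained in a closed vacuum initial data set. If $\pr\Omega$ is a sphere, then for some $m>0$ the complement of $\Omega$ can be chosen diffeomorphic to $\R^3$ minus a ball.
\end{thm*}

In particular, all untrapped Bartnik data have a vacuum extension (Corollary~\ref{coro-data}). Condition~\eqref{hyp} cannot simply be dropped (Remark~\ref{rem-sharp}).

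As in~\cite{M-S,ACC}, we build a collar on a path of metrics with fixed area form, which ends at a metric of constant curvature, and then glue the collar to a model. In those works the lapse is a large multiple of a first eigenfunction, and a positive eigenvalue pays for the change of shape. We instead make the lapse small and $K$ large, so that the collar is almost null. The normal component of $K$ then pays for the change of shape, and no eigenvalue condition is needed. In the null limit the constraints reduce to linear ordinary differential equations. As the collar widens, $\omega$ decays like the electric field in~\cite{ACC}, and the boundary data converge after rescaling to those of a flat spacetime.

Two ingredients are well known. The constraints can be written as a parabolic--hyperbolic system, as observed by R\'acz~\cite{Racz} following~\cite{Bartnik-93}. They become transport equations on a null hypersurface, see~\cite{Rendall}, and this has been combined with gluing in~\cite{Li-Yu,ACR}. The estimate we need is uniform in the passage from the first situation to the second.

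\begin{remark*}
The extensions constructed here are not time-symmetric, even if $\Omega$ is, and they may contain horizons. We make no claim about time-symmetric or horizon-free extensions, and hence none about the finiteness of the Bartnik mass.
\end{remark*}

Section~\ref{sec-data} describes the model spaces, states the gluing theorems we use, and introduces the set of boundary data that can be reached from a given surface. The almost null collars are constructed in Section~\ref{sec-collars}. In Section~\ref{sec-gluing} we attach them to the given data and to a model. Section~\ref{sec-main} contains the main theorem.

\section{Initial data sets for the vacuum Einstein equations}\label{sec-data}

All manifolds and tensors are smooth, and $\Sg$ denotes a closed, connected, orientable surface. We fix a smooth non-decreasing function $\chi\colon\R\to[0,1]$ with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$.

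Equations~\eqref{constraints} are invariant under \emph{rescaling}, $(\g,K)\mapsto(\lambda^2\g,\lambda K)$, and under $K\mapsto-K$. A vacuum initial data set without boundary is a spacelike hypersurface in a Ricci flat spacetime, with $K(X,Y)=\langle\nabla_X\mathbf T,Y\rangle$ for the future unit normal $\mathbf T$~\cite{FB}. Conversely, every spacelike hypersurface in such a spacetime inherits vacuum data.

A \emph{KID} on an open set $D\subset M$ is a non-zero element of the kernel of the formal adjoint of the linearized constraint operator on $D$. KIDs correspond to non-zero Killing fields of the spacetime near $D$~\cite{Moncrief}. The $1$-jet of a KID satisfies a linear ordinary differential equation along curves, whose coefficients depend continuously on $(\g,K)$ in $C^4$. By normalizing the $1$-jet at a point and passing to a limit, one sees that having no KIDs on a connected set $D$ is a $C^4$-open condition. There exist vacuum data that have no KIDs on arbitrarily small balls around some point~\cite{BCS}.

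Besides Euclidean space and the spatial Schwarzschild manifold, both with $K=0$, we use hyperbolic manifolds $(W,\g)$ with $K=\g$. These are the slices $\{\tau=1\}$ of the flat spacetimes $-d\tau^2+\tau^2\g$, so they are vacuum.

\begin{lemma}\label{lemma-model}
For every $\Sg$ there is a compact, connected, orientable hyperbolic $3$-manifold $(W,\g)$ with $\pr W\cong\Sg$ such that:
\begin{enumerate}[(i)]
\item $\pr W=\{s_0\}\times\Sg$ has a neighborhood $[s_0,s_1]\times\Sg$ on which $\g=ds^2+f(s)^2\hat g$, where $R(\hat g)=2\kappa$ for a constant $\kappa$, and
\[
f>0,\qquad f'>0,\qquad (f')^2=\kappa+f^2;
\]
\item for $s\in[s_0,s_1)$, the data $(\g,K=\g)$ have no KIDs on $W\setminus([s_0,s]\times\Sg)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a sphere, remove a small ball from a closed hyperbolic manifold; then $f=\sinh s$. For a torus, remove a cusp neighborhood from the figure-eight knot complement; then $f=e^s$. For genus at least two, take a compact hyperbolic manifold with connected totally geodesic boundary of that genus~\cite{PZ} and remove a thin collar; then $f=\cosh s$. This gives (i).

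Let $\Gamma\subset SO^+(3,1)$ be the holonomy group of $W$. Its limit set is not contained in a round circle. Indeed, it is the whole sphere in the first two cases, and in the third case the convex core has non-empty interior. Thus $\Gamma$ preserves no point or plane in $\mathbb H^3$, and no set of one or two points at infinity. The domain in (ii) has the same holonomy group. A KID on it gives a $\Gamma$-invariant Killing field $x\mapsto Ax+a$ of Minkowski space, so $A$ and $a$ are both $\Gamma$-invariant. If $a\neq0$, then $\Gamma$ preserves a point, a point at infinity or a plane, according to the causal type of $a$. If $A\neq0$, then $\Gamma$ preserves the set of zeros at infinity of the corresponding Killing field of $\mathbb H^3$, which has one or two elements. Both are impossible.
\end{proof}

We will use three gluing theorems. The first is due to Corvino--Schoen~\cite{CS} and Chru\'sciel--Delay~\cite{CD}.

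\begin{thm}[Localized correction]\label{thm-CS}
Let $D$ be a relatively compact, connected, smooth domain without KIDs in a vacuum initial data set $(M,\g,K)$. Suppose that $(\g_j,K_j)\to(\g,K)$ smoothly on $\overline D$, and that all $(\g_j,K_j)$ are vacuum outside a fixed compact subset of $D$. Then, for large $j$, there are smooth vacuum data on $\overline D$ that agree with $(\g_j,K_j)$ to infinite order on $\pr D$ and converge to $(\g,K)$ in $C^4$.
\end{thm}

The second is due to Chru\'sciel, Isenberg and Pollack~\cite{CIP}.

\begin{thm}[Connected sums]\label{thm-CIP}
For $i=1,2$, let $D_i$ be a relatively compact, connected, smooth domain without KIDs in a vacuum initial data set $M_i$. Then the connected sum of $M_1$ and $M_2$, taken at points of $D_1$ and $D_2$, carries vacuum data that agree with the given ones on $M_1\setminus D_1$ and $M_2\setminus D_2$.
\end{thm}

The third is a special case of the obstruction-free gluing of Czimek--Rodnianski~\cite{CR}, in the form given by Mao--Oh--Tao~\cite{MOT}.

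\begin{thm}[Small data]\label{thm-MOT}
There are $m_*,\eta_*>0$ with the following property. Let $(\g,K)$ be smooth vacuum data on $\{1\le|x|\le2\}\subset\R^3$ with $\|\g-\delta\|_{C^3}+\|K\|_{C^2}<\eta_*$. Then there are smooth vacuum data on $\{|x|\ge1\}$ that agree with $(\g,K)$ near $|x|=1$, and with the spatial Schwarzschild manifold of mass $m_*$ outside a compact set.
\end{thm}

To obtain this from~\cite{MOT}, take the outer data there to be Schwarzschild of mass $m_*$ in isotropic coordinates, with $\eta_*\ll m_*\ll1$. The difference of the energies is then positive and comparable to $m_*$. The differences of the other nine charges are $O(\eta_*)$, and the squared norms of both data sets are $O(m_*^2)$. So both are much smaller than the energy difference, as required there.

\subsection{Bartnik data and continuations}

It is convenient to replace $H$ and $P$ by the null expansions $\theta_\pm=H\pm P$, which are the tangential divergences of $\nu\pm\mathbf T$.

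\begin{definition}
\emph{Bartnik data} on $\Sg$ are $4$-tuples $\fb=(g,\theta_+,\theta_-,\omega)$ consisting of a metric, two functions and a $1$-form. For a constant $\lambda>0$, the \emph{rescaling} and the \emph{boost} of $\fb$ are
\begin{equation*}
S_\lambda\fb=(\lambda^2g,\lambda^{-1}\theta_+,\lambda^{-1}\theta_-,\omega),\qquad
B_\lambda\fb=(g,\lambda\theta_+,\lambda^{-1}\theta_-,\omega).
\end{equation*}
\end{definition}

On a cylinder $I\times\Sg$ we always take $\nu$ to point towards increasing values in $I$. Rescaling an initial data set by $\lambda$ changes the Bartnik data of a surface by $S_\lambda$.

\begin{definition}
A \emph{seed} is a vacuum initial data set on $[0,1)\times\Sg$. Its Bartnik data $\fb_o$ are those of $\{0\}\times\Sg$. A \emph{continuation} of the seed is a vacuum initial data set on a cylinder over $\Sg$ that agrees with the seed near its initial boundary.

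Consider the Bartnik data of all interior level surfaces in all rescaled continuations, pulled back by arbitrary diffeomorphisms of $\Sg$. We denote by $\cA$ the $C^\infty$-closure of this set.
\end{definition}

The set $\cA$ is closed, it is invariant under rescalings and diffeomorphisms, and it contains $\fb_o$. We will show that if $\theta_+>0$ for $\fb_o$, then $\cA$ contains the boundary data of the models above.

\section{Collar extensions with a second fundamental form}\label{sec-collars}

A \emph{collar} is an initial data set on $[0,T]\times\Sg$ of the form
\begin{equation}\label{collar}
\begin{split}
\g&=v^2dt^2+g_t,\qquad g_t=e^{2t}\bar g(t),\\
K&=cv\,dt^2+v\,(dt\otimes\omega+\omega\otimes dt)+\tfrac12Pg_t+v^{-1}\xi .
\end{split}
\end{equation}
Here $v>0$, $c$ and $P$ are functions, $\omega$ is a path of $1$-forms on $\Sg$, and $\xi$ is a path of $g_t$-trace-free symmetric $2$-tensors. As in~\cite{M-S,ACC}, the metrics $\bar g(t)$ are required to have the same area form. Hence
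\[
\sigma=\tfrac12e^{2t}\bar g'(t)
\]
is trace-free, and the level surfaces have second fundamental form $A=v^{-1}(g_t+\sigma)$ and mean curvature $H=2/v$. We call $(\bar g,c,\xi)$ the \emph{free data}.

Conversely, any initial data set has the form~\eqref{collar} on one side of a closed surface with $H>0$, for some small $T$. To see this, move the surface with normal speed $2/H$. This is inverse mean curvature flow, which has a smooth solution for a short time.

For a metric $h$ and an area form $\mu$ on $\Sg$, let $[h]_\mu$ be the metric conformal to $h$ with area form $\mu$. Below, $\Delta$, $\nabla$, $\dv$, norms and $R=R(g_t)$ refer to $g_t$, and $d$ is the differential on $\Sg$.

\begin{lemma}\label{lemma-system}
The collar~\eqref{collar} is vacuum if and only if
\begin{equation}\label{system}
\begin{split}
\pr_tv&=\tfrac12v^2\Delta v+\tfrac12v^3\big(|\omega|^2-\tfrac12R\big)
+\tfrac12v\big(3+\tfrac12|\sigma|^2+\tfrac12|\xi|^2-cvP-\tfrac14v^2P^2\big),\\
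\pr_tP&=v\dv\omega+2\omega(\nabla v)-P+v^{-1}\big(2c-\langle\sigma,\xi\rangle\big),\\
\pr_t\omega&=\tfrac12v\,dP-\tfrac12P\,dv-2\omega+dc-\dv\xi .
\end{split}
\end{equation}
For given free data and initial values $(v,P,\omega)$ with $v>0$, this system has a unique smooth solution for a short time.
\end{lemma}

\begin{proof}
Write $a=K(\nu,\nu)$, and let $K^\top$ be the tangential part of $K$. For any metric $v^2dt^2+g_t$ we have
\begin{align*}
R(\g)&=R-2v^{-1}\Delta v-2v^{-1}\pr_tH-H^2-|A|^2,\\
(\tr_\g K)^2-|K|_\g^2&=2aP+P^2-|K^\top|^2-2|\omega|^2,\\
v\,(\dv_\g K-d\tr_\g K)(\nu)&=-\pr_tP+v\dv\omega+2\omega(\nabla v)+v\big(aH-\langle A,K^\top\rangle\big),\\
v\,(\dv_\g K-d\tr_\g K)|_{T\Sg}&=\pr_t\omega+vH\omega+\dv(vK^\top)-d(va)-v\,dP .
\end{align*}
The first line combines the Gauss equation with the variation of $H$. The last two follow from
\[
(\dv_\g K)(X)=\dv_\g\big(K(X,\cdot)\big)-\tfrac12\langle K,\mathcal L_X\g\rangle_\g,
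\]
applied to $X=\nu$ and to $t$-independent vector fields on $\Sg$. Substituting $H=2/v$, $A=(g_t+\sigma)/v$, $a=c/v$ and $K^\top=\frac12Pg_t+\xi/v$ gives~\eqref{system}.

The first equation in~\eqref{system} is parabolic and contains no derivatives of $(P,\omega)$. The other two, after the last is multiplied by $2$, form a symmetric hyperbolic system for $(P,\omega)$ whose source contains at most first derivatives of $v$. Local existence and uniqueness for such composite systems are classical~\cite{VH}; see~\cite{Racz} for the case of the constraints.
\end{proof}

To describe almost null collars, we fix $\eps\in(0,1]$ and set
\begin{equation}\label{variables}
v=\eps V,\qquad \theta_-=\frac2v-P=\eps b,\qquad \xi=\sigma-\eps\zeta .
\end{equation}
Then $\theta_+=4(\eps V)^{-1}-\eps b$ and $vP=2-\eps^2Vb$. In the unknowns $U=(V,b,\omega)$, the system~\eqref{system} reads
\begin{equation}\label{system-eps}
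\begin{split}
\pr_tV&=\tfrac12\eps^2V^2\Delta V+\big(1-c+\tfrac14|\sigma|^2+\tfrac14|\xi|^2\big)V+\eps^2G,\\
\pr_tb&=-V\dv\omega-\Delta V-2\omega(\nabla V)+V\big(\tfrac12R-|\omega|^2\big)\\
&\qquad-(2+c)b+\tfrac14\eps^2Vb^2-\tfrac12V^{-1}|\zeta|^2,\\
\pr_t\omega&=-\tfrac12\eps^2V\,db-\big(2V^{-1}-\tfrac12\eps^2b\big)dV-2\omega+dc-\dv\xi,
\end{split}
\end{equation}
where
\[
G=\tfrac12V^3\big(|\omega|^2-\tfrac12R\big)+\tfrac12(1+c)V^2b-\tfrac18\eps^2V^3b^2 .
\]
This system also makes sense for $\eps=0$. The next lemma shows that its solutions depend continuously on $\eps$, including at $\eps=0$. It also allows large changes of the free data on very short intervals.

\begin{lemma}[Stability lemma]\label{lemma-stability}
Let $\eps_j\in(0,1]$ converge to $\eps_\infty\in[0,1]$. Let $(\bar g_j,c_j,\zeta_j)$ and $(\bar g,c,\zeta)$ be smooth free data on $[0,T]$ such that, for every $k$,
\begin{align*}
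\bar g_j&\to\bar g&&\text{in }C^0([0,T];C^k(\Sg)),\\
(\bar g_j',c_j,\zeta_j)&\to(\bar g',c,\zeta)&&\text{in }L^2([0,T];C^k(\Sg)).
\end{align*}
Let $U=(V,b,\omega)$, with $V>0$, be a smooth solution of~\eqref{system-eps} on $[0,T]$ for $\eps_\infty$ and $(\bar g,c,\zeta)$. Let $U_j$ be the solution for $\eps_j$ and $(\bar g_j,c_j,\zeta_j)$, with initial values $U_j(0)\to U(0)$ in $C^\infty(\Sg)$.

Then, for large $j$, the solution $U_j$ exists on $[0,T]$ with $V_j>0$, and $U_j\to U$ in $C^0([0,T];C^k(\Sg))$ for every $k$. If the free data converge smoothly on $[t_0,T]\times\Sg$, then so do the solutions.
\end{lemma}

\begin{proof}
Write $\eps=\eps_j$ and $(w,\beta,\eta)=U_j-U$. We take all operators and the Sobolev norms $\|\cdot\|_s$ with respect to $e^{2t}\bar g_j(t)$. These norms are equivalent to fixed ones, uniformly in $j$ and $t$. For an integer $s\ge4$, put
\begin{equation*}
E_s=\|w\|_{s+1}^2+\|\eta\|_s^2+\tfrac12\eps^2\|\beta\|_s^2+\|\beta\|_{s-1}^2 .
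\end{equation*}
By the Sobolev inequality, there is $e_0>0$ such that $E_4\le e_0$ implies $V_j\ge\frac12\min V$ and $\|w\|_{C^2}+\|\beta\|_{C^1}+\|\eta\|_{C^1}\le1$. We work on an interval where $E_4\le e_0$. Constants may depend on $s$, $U$ and the bounds for the metrics $\bar g_j$, but not on $j$ or $\eps$.

Let $r=(r_1,r_2,r_3)$ be the right-hand side of the $j$-th system evaluated at $U$, minus $\pr_tU$. Set
\[
\rho_j(t)=\|r(t)\|_{s+1},\qquad \Lambda_j(t)=1+\|(\sigma_j,c_j,\zeta_j)(t)\|_{C^{s+2}}^2 .
\]
The system is at most quadratic in $(\sigma,c,\zeta)$ and their derivatives along $\Sg$. Hence $\rho_j\to0$ in $L^1(0,T)$, and $\Lambda_j$ is bounded in $L^1(0,T)$. Subtracting the equations gives
\begin{align*}
\pr_tw&=\tfrac12\eps^2V_j^2\Delta w+Q_0+\eps^2Q_1+r_1,\\
\pr_t\beta&=-V_j\dv\eta-\Delta w+Q_2+r_2,\\
\pr_t\eta&=-\tfrac12\eps^2V_j\,d\beta+Q_3+r_3 .
\end{align*}
Here $Q_0=(1-c_j+\frac14|\sigma_j|^2+\frac14|\xi_j|^2)w$. The terms $Q_1,Q_2,Q_3$ are smooth functions of $(w,\nabla w,\beta,\eta)$ that vanish at the origin. Among $(\sigma_j,c_j,\zeta_j)$, the term $Q_1$ involves only $c_j$, and it is affine in $c_j$. The term $Q_3$ depends on $\beta$ only through $\eps^2\beta$. The Moser estimates for compositions and products~\cite[Chapter 13]{Taylor} therefore give
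\begin{equation}\label{moser}
\begin{split}
\|Q_0\|_{s+1}+\eps\|Q_2\|_s+\|Q_2\|_{s-1}+\|Q_3\|_s&\le C\Lambda_jE_s^{1/2},\\
\eps\|Q_1\|_s&\le C\Lambda_j^{1/2}E_s^{1/2}.
\end{split}
\end{equation}

We now differentiate $E_s$. The time dependence of the norms contributes at most $C\Lambda_jE_s$. Integration by parts and the commutator estimate in~\cite[Chapter 13]{Taylor} give, for some $c_0>0$,
\begin{align*}
\tfrac12\eps^2\langle V_j^2\Delta w,w\rangle_{s+1}&\le-c_0\eps^2\|w\|_{s+2}^2+C\eps^2\|w\|_{s+2}\|w\|_{s+1},\\
\eps^2\langle Q_1,w\rangle_{s+1}&\le C\,\eps\|Q_1\|_s\cdot\eps\|w\|_{s+2}.
\end{align*}
The weight $\frac12\eps^2$ in $E_s$ makes the top-order hyperbolic terms cancel after an integration by parts, so
\begin{equation*}
\tfrac12\eps^2\big|\langle V_j\dv\eta,\beta\rangle_s+\langle V_j\,d\beta,\eta\rangle_s\big|
\le C\eps^2\big(\|\eta\|_s+\|w\|_s\big)\big(\|\beta\|_s+\|w\|_s\big)+CE_s\le CE_s .
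\end{equation*}
The remaining principal terms come from the equation for $\beta$, and they satisfy
\begin{align*}
\eps^2|\langle\Delta w,\beta\rangle_s|&\le C\,\eps\|w\|_{s+2}\,E_s^{1/2},\\
|\langle V_j\dv\eta+\Delta w,\beta\rangle_{s-1}|&\le CE_s .
\end{align*}
By Young's inequality, all terms containing the factor $\eps\|w\|_{s+2}$ are absorbed by $-c_0\eps^2\|w\|_{s+2}^2$, at the cost of $C\Lambda_jE_s$. With~\eqref{moser} we obtain
\[
\frac{d}{dt}E_s\le C\Lambda_jE_s+C\rho_jE_s^{1/2},
\]
and hence
\begin{equation}\label{gronwall}
E_s(t)^{1/2}\le\Big(E_s(0)^{1/2}+C\int_0^T\rho_j\Big)\exp\Big(C\int_0^T\Lambda_j\Big).
\end{equation}

The right-hand side tends to $0$ as $j\to\infty$. For $s=4$ and large $j$, this shows that $E_4$ stays below $e_0/2$ as long as $U_j$ exists. Then~\eqref{gronwall} bounds all Sobolev norms of $U_j$, while $V_j\ge\frac12\min V$. So $U_j$ extends smoothly to the endpoint of any interval of existence, and by Lemma~\ref{lemma-system} it exists on $[0,T]$. The convergence follows from~\eqref{gronwall}. For the last assertion, use~\eqref{system-eps} to express the $t$-derivatives.
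\end{proof}

We can now construct the collars. Note that no condition is placed on $g_o$, $\theta_-$ or $\omega_o$.

\begin{prop}\label{prop-collar}
Let $\fb_o=(g_o,\theta_+,\theta_-,\omega_o)$ be Bartnik data with $\theta_+>0$, and let $\hat g$ be a metric on $\Sg$ with constant scalar curvature $2\kappa$. After pulling $\hat g$ back by a diffeomorphism, there is $r_o>0$ such that the following holds. For every $T\ge1$ and all sufficiently small $\eps>0$, there is a vacuum collar on $[0,T]\times\Sg$ whose Bartnik data are $B_{1/\eps}\fb_o$ at $t=0$, and whose Bartnik data $\fb_{\eps,T}$ at $t=T$ satisfy
\begin{equation}\label{limit}
\lim_{T\to\infty}\ \lim_{\eps\to0}\ S_{r_o^{-1}e^{-T}}B_\eps\fb_{\eps,T}=(\hat g,4,\kappa,0)\qquad\text{in }C^\infty(\Sg).
\end{equation}
\end{prop}

\begin{proof}
Choose $r_o$ so that $r_o^2\hat g$ and $g_o$ have the same area. By Moser's theorem~\cite{Moser}, we may assume that they have the same area form $\mu$. Define
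\[
\bar g(t)=\big[(1-\chi(t))g_o+\chi(t)r_o^2\hat g\big]_\mu,\qquad \varrho=r_oe^t .
\]
For $t\ge1$ we have $g_t=\varrho^2\hat g$ and $\sigma=0$. Choose any positive function $V$ on $[0,\infty)\times\Sg$ with $V=4/\theta_+$ at $t=0$ and $V=\varrho$ for $t\ge1$. Complete the free data by
\begin{equation}\label{choice}
\zeta=0,\qquad c=1+\tfrac12|\sigma|^2-\pr_t\log V .
\end{equation}
Then $\xi=\sigma$, and $V$ solves the first equation of~\eqref{system-eps} for $\eps=0$. The other two equations become
\begin{align*}
\pr_t\omega+2\omega&=dc-2\,d\log V-\dv\sigma,\\
\pr_tb+(2+c)b&=-V\dv\omega-\Delta V-2\omega(\nabla V)+V\big(\tfrac12R-|\omega|^2\big).
\end{align*}
The first is a linear ordinary differential equation for $\omega$. Once it is solved, the second is one for $b$. So there is a smooth solution on $[0,\infty)$ with $\omega(0)=\omega_o$ and $b(0)=\theta_-$.

For $t\ge1$ we have $c=0$ and $dV=0$. Hence $\omega=\varrho^{-2}\omega_*$ for a fixed $1$-form $\omega_*$, and
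\[
\pr_t(\varrho^2b)=\kappa\varrho-\varrho^{-1}\dv_{\hat g}\omega_*-\varrho^{-3}|\omega_*|^2_{\hat g}.
\]
Since $\pr_t\varrho=\varrho$, it follows that
\begin{equation}\label{asymptotics}
\varrho\,b=\kappa+O(\varrho^{-1}),\qquad \omega=O(\varrho^{-2})\qquad\text{in every }C^k(\Sg,\hat g).
\end{equation}

For small $\eps$ the data $B_{1/\eps}\fb_o$ have $H>0$. Under~\eqref{variables} they correspond to the initial values
\[
V_\eps(0)=\frac{4}{\theta_++\eps^2\theta_-},\qquad b_\eps(0)=\theta_-,\qquad \omega_\eps(0)=\omega_o .
\]
Fix $T$. By Lemma~\ref{lemma-stability}, the solution $(V_\eps,b_\eps,\omega_\eps)$ with the free data above exists on $[0,T]$ for small $\eps$, and it converges to $(V,b,\omega)$ as $\eps\to0$. It defines a vacuum collar by Lemma~\ref{lemma-system}. At $t=T$,
\[
B_\eps\fb_{\eps,T}=\big(\varrho^2\hat g,\ 4V_\eps^{-1}-\eps^2b_\eps,\ b_\eps,\ \omega_\eps\big)\longrightarrow\big(\varrho^2\hat g,\ 4\varrho^{-1},\ b,\ \omega\big).
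\]
Applying $S_{1/\varrho}$ gives $(\hat g,4,\varrho b,\omega)$, and~\eqref{limit} follows from~\eqref{asymptotics}.
\end{proof}

\section{Gluing methods for vacuum collars}\label{sec-gluing}

The collars of Proposition~\ref{prop-collar} start from boosted data, and they match the seed only at the level of Bartnik data. The next two lemmas deal with these two points. Throughout this section a seed is fixed.

\begin{lemma}[Bending lemma]\label{lemma-boost}
$B_\lambda\cA\subset\cA$ for every $\lambda>0$.
\end{lemma}

\begin{proof}
Since $B_\lambda$ is continuous and commutes with rescalings and diffeomorphisms, it suffices to consider the data $\fb$ of an interior level surface $\Sg_0$ of a continuation. Let $s$ be the signed distance from $\Sg_0$ in the continuation. In Gaussian coordinates, the spacetime metric near $\Sg_0$ is $-d\tau^2+\g_\tau$, and the continuation is $\{\tau=0\}$. Put $\varphi=\log\lambda$. For small $\delta>0$, replace $\{\tau=0,\ s\ge0\}$ by the graph
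\[
\tau=\tanh\varphi\int_0^s\chi(s'/\delta)\,ds',\qquad 0\le s<3\delta .
\]
It joins $\{\tau=0,\ s\le0\}$ smoothly. Its slope is at most $|\tanh\varphi|<1$ and it is $O(\delta)$-close to $\Sg_0$, so it is spacelike for small $\delta$. We thus obtain a new continuation.

Along its level surface $\{s=2\delta\}$, the coordinates $s$ and $\tau$ are constant, and the graph is tangent to $\pr_s+\tanh\varphi\,\pr_\tau$. As $\delta\to0$, this surface converges smoothly to $\Sg_0$, and its normal frame converges smoothly to
\[
\nu'=\cosh\varphi\,\nu+\sinh\varphi\,\mathbf T,\qquad \mathbf T'=\sinh\varphi\,\nu+\cosh\varphi\,\mathbf T .
\]
Bartnik data depend only on the surface and its normal frame. We have $\nu'\pm\mathbf T'=\lambda^{\pm1}(\nu\pm\mathbf T)$. Since $\varphi$ is constant, $\langle\nabla_X\mathbf T',\nu'\rangle=\langle\nabla_X\mathbf T,\nu\rangle$ for tangential $X$. So the Bartnik data of $\{s=2\delta\}$ converge to $B_\lambda\fb$.
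\end{proof}

\begin{lemma}\label{lemma-attach}
Let $(\g,K)$ be a vacuum collar on $[0,T]\times\Sg$ whose Bartnik data at $t=0$ belong to $\cA$, and let $0<t_0<T$. Then there is a sequence of rescaled continuations that end in $[t_0,T]\times\Sg$ and converge smoothly to $(\g,K)$ there. In particular, the Bartnik data of the collar at $t=T$ belong to $\cA$.
\end{lemma}

\begin{proof}
Let $(\bar g,c,\xi)$ be the free data of the collar, and let $\fb=(g,\theta_+,\theta_-,\omega)$ be its data at $t=0$. Choose rescaled continuations with interior level surfaces $\Sg_j$ whose data $\fb_j$ converge to $\fb$. Let $g_j$ and $\mu_j$ be the metric and area form of $\Sg_j$. For large $j$ the surface $\Sg_j$ has $H>0$. So just beyond $\Sg_j$, the $j$-th continuation is a collar, with free data $(\bar g_j^0,c_j^0,\xi_j^0)$ on a short interval.

Put $\bar g^1_j(t)=\bar g(t)+g_j-g$, which is a metric for large $j$. For small $\delta_j>0$ let $\chi_j(t)=\chi(t/\delta_j-1)$, and define free data on $[0,T]$ by
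\begin{align*}
\bar g_j&=\big[(1-\chi_j)\bar g_j^0+\chi_j\bar g_j^1\big]_{\mu_j},\\
c_j&=(1-\chi_j)c_j^0+\chi_jc,\\
\xi_j&=\text{the $\bar g_j$-trace-free part of }(1-\chi_j)\xi_j^0+\chi_j\xi .
\end{align*}
On $[0,\delta_j]$ these are the free data of the continuation. On $[2\delta_j,T]$ they are given by expressions that do not involve $\delta_j$ and converge smoothly to $(\bar g,c,\xi)$.

We have $\bar g_j^0(0)=g_j=\bar g_j^1(0)$, so $\chi_j'\,(\bar g_j^1-\bar g_j^0)$ stays bounded as $\delta_j\to0$. Thus, for fixed $j$, the $C^j(\Sg)$-norms of $\bar g_j'$, $c_j$ and $\xi_j$ on $[0,2\delta_j]$ are bounded independently of $\delta_j$. Choose $\delta_j<1/j$ so small that their $L^2$-norms over $[0,2\delta_j]$ are less than $1/j$.

The hypotheses of Lemma~\ref{lemma-stability} now hold with $\eps_j=1$ and the initial values determined by $\fb_j$. For large $j$ we obtain vacuum collars on $[0,T]\times\Sg$ that converge smoothly to $(\g,K)$ on $[t_0,T]\times\Sg$. By uniqueness in Lemma~\ref{lemma-system}, the $j$-th collar agrees with the $j$-th continuation on $[0,\delta_j]$. So it attaches smoothly to the part of that continuation before $\Sg_j$.

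Finally, the data of the collar at each $t\in(t_0,T)$ lie in $\cA$, and $\cA$ is closed.
\end{proof}

\begin{prop}\label{prop-reach}
Suppose that the seed has $\theta_+>0$. Then $(\hat g,4,\kappa,0)\in\cA$ for every metric $\hat g$ on $\Sg$ with constant scalar curvature $2\kappa$.
\end{prop}

\begin{proof}
By Lemma~\ref{lemma-boost}, $B_{1/\eps}\fb_o\in\cA$. Lemma~\ref{lemma-attach}, applied to the collars of Proposition~\ref{prop-collar}, gives $\fb_{\eps,T}\in\cA$. The set $\cA$ is closed and invariant under boosts, rescalings and diffeomorphisms, so the claim follows from~\eqref{limit}.
\end{proof}

\subsection{Smooth gluing to a model space}

We now cap off a continuation with one of the models of Section~\ref{sec-data}. An \emph{extension} of the seed is a connected vacuum initial data set $N$ with $\pr N=\Sg$ that agrees with the seed near $\pr N$.

\begin{prop}\label{prop-glue}
Suppose that the seed has $\theta_+>0$.
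\begin{enumerate}[(a)]
\item There is a compact extension whose interior contains a relatively compact, connected, smooth domain without KIDs.
\item If $\Sg\cong\bS^2$, there is an extension diffeomorphic to $\R^3$ minus a ball that coincides with the end of a spatial Schwarzschild manifold of positive mass outside a compact set.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Let $(W,\g)$ be as in Lemma~\ref{lemma-model}, with $K=\g$. In the coordinate $t=\log(f(s)/f(s_0))$, the neighborhood $[s_0,s_1]\times\Sg$ is a vacuum collar $[0,T]\times\Sg$. Evaluate $f$ and $f'$ at $s_0$ and use $(f')^2-f^2=\kappa$. The Bartnik data at $t=0$ are
\[
\Big(f^2\hat g,\ \frac{2(f'+f)}{f},\ \frac{2(f'-f)}{f},\ 0\Big)=S_fB_{(f'+f)/2}\,(\hat g,4,\kappa,0).
\]
They belong to $\cA$ by Proposition~\ref{prop-reach} and Lemma~\ref{lemma-boost}. By Lemma~\ref{lemma-attach}, there are rescaled continuations that converge smoothly to $(\g,K)$ on $[T/4,T]\times\Sg$.

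Use a fixed cut-off function to interpolate from these continuations to $(\g,K)$ over $[T/2,3T/4]\times\Sg$, and use $(\g,K)$ on the rest of $W$. On the closure of $D=W\setminus([0,T/4]\times\Sg)$, the resulting data converge smoothly to $(\g,K)$. They are vacuum outside $[T/2,3T/4]\times\Sg$. By Lemma~\ref{lemma-model}, $(\g,K)$ has no KIDs on $D$. So Theorem~\ref{thm-CS} corrects the data on $D$ to vacuum data, which still join the continuation smoothly along $\pr D$. The corrected data converge in $C^4$, and hence they eventually have no KIDs on $D$. Fix such a member of the sequence and undo the rescaling.

(b) Let $g_*$ be the unit round metric. The Euclidean annulus $\{\frac12\le|x|\le2\}$ with $K=0$ is a vacuum collar, with $t=\log(2|x|)$. Its data at $t=0$ are
\[
\big(\tfrac14g_*,4,4,0\big)=S_{1/2}B_{1/2}(g_*,4,1,0)\in\cA .
\]
By Lemma~\ref{lemma-attach}, some rescaled continuation satisfies the hypothesis of Theorem~\ref{thm-MOT} on $\{1\le|x|\le2\}$. Apply that theorem and undo the rescaling.
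\end{proof}

\section{Extensions with untrapped boundary}\label{sec-main}

\begin{thm}\label{thm-main}
Let $\Sg$ be a closed, connected, orientable surface, and consider a seed on $[0,1)\times\Sg$ whose Bartnik data satisfy $\theta_+>0$ everywhere or $\theta_->0$ everywhere. Then the seed has smooth vacuum extensions $N$ of each of the following kinds.
\begin{enumerate}[(i)]
\itemsep0.5em
\item $N$ is compact.
\item For any prescribed $m>0$, $N$ coincides outside a compact set with the end of the spatial Schwarzschild manifold of mass $m$.
\item If $\Sg\cong\bS^2$, then $N$ is diffeomorphic to $\R^3$ minus a ball and is as in \textup{(ii)} for some $m>0$.
\end{enumerate}
\end{thm}

\begin{proof}
Replacing $K$ by $-K$ interchanges $\theta_+$ and $\theta_-$, so we may assume that $\theta_+>0$. Then (i) and (iii) are contained in Proposition~\ref{prop-glue}.

For (ii), take vacuum data that have no KIDs on arbitrarily small balls around a point~\cite{BCS}. On the boundary of a small geodesic ball $D_2$, the mean curvature is large and $P$ is bounded, so $\theta_+>0$. By (iii), $D_2$ lies in a vacuum initial data set $M_2\cong\R^3$ with a Schwarzschild end. Rescale $M_2$ so that its mass is $m$. Let $M_1$ be the compact extension from Proposition~\ref{prop-glue}(a), and let $D_1\subset M_1$ be its domain without KIDs. Theorem~\ref{thm-CIP} gives vacuum data on $M_1\#M_2$ that are unchanged near $\pr M_1$ and in the end of $M_2$.
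\end{proof}

The next corollary contains the theorem stated in the introduction. It allows arbitrary matter in the interior of the region.

\begin{coro}\label{coro-domain}
Let $\Omega$ be a compact connected domain with smooth non-empty boundary in an orientable initial data set that is vacuum near $\pr\Omega$. Suppose that~\eqref{hyp} holds on each component of $\pr\Omega$. Then $\Omega$ is contained in a smooth, complete initial data set $M$ that is vacuum outside $\Omega$. One can choose $M$ to be closed, or to coincide outside a compact set with a Schwarzschild end of any prescribed mass $m>0$. If $\pr\Omega\cong\bS^2$, then for some $m>0$ one can also arrange that $M\setminus\Omega$ is diffeomorphic to $\R^3$ minus a ball.
\end{coro}

\begin{proof}
A thin exterior neighborhood of each component of $\pr\Omega$ is a seed. Attach an extension of the desired kind from Theorem~\ref{thm-main} to one component, and compact extensions to all the others.
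\end{proof}

\begin{coro}\label{coro-data}
Let $g$ be any metric and $\omega$ any $1$-form on $\Sg$, and let $H$ and $P$ be functions with $H>|P|$. Then $(g,H,P,\omega)$ are the boundary data of vacuum initial data sets of each of the kinds in Theorem~\ref{thm-main}. In particular, the infimum of the ADM mass over all asymptotically flat vacuum extensions, with no restriction on topology or horizons, is at most zero.
\end{coro}

\begin{proof}
Solve~\eqref{system} for a short time with free data $\bar g\equiv g$, $c=0$, $\xi=0$ and initial values $(2/H,P,\omega)$. This gives a seed with the given Bartnik data, and Theorem~\ref{thm-main} applies.
\end{proof}

\begin{remark}\label{rem-sharp}
Some condition such as~\eqref{hyp} is necessary. Let $\Omega=\{1\le r\le2\}$ be a shell in the spatial Schwarzschild manifold of negative mass. On its inner boundary, $\theta_+=\theta_-<0$ with respect to the normal pointing out of $\Omega$.

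Suppose that $\Omega$ were contained in a complete vacuum initial data set. After passing to a cover, we may assume that this manifold is orientable, hence spin, and that the sphere $\{r=3/2\}$ separates it. Replace the side containing $\{r=2\}$ by the Schwarzschild end $\{r\ge3/2\}$. The result is a complete vacuum initial data set with an end of negative mass. This contradicts the positive mass theorem for complete spin initial data sets with arbitrary other ends~\cite{CLZ}.
\end{remark}

\end{document}
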